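# Sharp off-diagonal estimates for maximal averages over curves in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to the boundary, all pairs $(p,q)$ for which the local maximal operator over dilates of a nondegenerate curve in $\mathbb R^n$ maps $L^p$ to $L^q$. This was known for $n=2$ (Schlag) and $n=3$ (Beltran–Duncan–Hickman). For $n\ge4$ the sharp range was known only on the diagonal $p=q$. We also solve the problem for all curves of finite type, and prove sharp estimates relative to fractal measures. The only deep input is the Bourgain–Demeter–Guth decoupling theorem.

## 1. Introduction

Let $n\ge2$, let $I_0$ be a compact interval, and let $\gamma:I_0\to\mathbb R^n$ be smooth. Let $\Gamma(s)$ be the matrix with columns $\gamma'(s),\dots,\gamma^{(n)}(s)$. The curve is *nondegenerate* if $\det\Gamma$ never vanishes. For Borel $f$ put
$$\mathcal M_\gamma f(x)=\sup_{1\le t\le2}\int_{I_0}|f(x-t\gamma(s))|\,ds .$$
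The *type set* of $\mathcal M_\gamma$ is the set of $(1/p,1/q)\in[0,1]^2$ for which $\mathcal M_\gamma:L^p\to L^q$ is bounded.

### Previous results for nondegenerate curves

- For $n=2$, Bourgain [B] proved the diagonal bound for $p>2$. Schlag [S] found the closure of the type set; see also [SS].
- For $n=3$, the diagonal range $p>3$ is due to Ko–Lee–Oh [KLO1] and Beltran–Guo–Hickman–Seeger [BGHS]. Beltran, Duncan and Hickman [BDH] found the closure of the type set.
- For $n\ge4$, diagonal bounds were proved for $p>2n-2$ by Ko–Lee–Oh [KLO2], and for $p>2n-4$ by Gan–Maldague–Oh [GMO]. After a further improvement for $n\geq 5$ by Oh–Woo [OW], Gan, Oh and Shin [GOS] recently proved the sharp range $p>n$.

For $n\ge4$ these works give non-sharp off-diagonal bounds. For instance, interpolating the sharp local smoothing theorem of [GMO] with the $L^1\to L^\infty$ bound reaches the critical line $n/q=(n-1)/p$ only for $q\ge4n-4+\frac1{n-1}$. We show that the true threshold is $\frac{3n+2}2+\frac1{n-1}$.

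### New results

**Theorem 1.** Let $\gamma$ be nondegenerate. Then $\mathcal M_\gamma:L^p(\mathbb R^n)\to L^q(\mathbb R^n)$ is bounded if
$$1\le p\le q<\infty,\qquad \frac nq>\frac{n-1}p,\qquad \frac{n(n+1)}{2p}<1+\frac{n(n-1)}{2q}.$$
The closure of the type set is the triangle with vertices
$$(0,0),\qquad\Big(\frac1n,\frac1n\Big),\qquad\Big(\frac2{3n-1},\frac{2(n-1)}{n(3n-1)}\Big).$$

This is new for every $n\ge4$. We make no claim on the two off-diagonal edges of the triangle.

Next let $V_j(s)=\operatorname{span}\{\gamma'(s),\dots,\gamma^{(j)}(s)\}$ and $V_0(s)=\{0\}$. The curve has *finite type* if for every $s$ some $V_j(s)$ equals $\mathbb R^n$. Every real analytic curve not contained in an affine hyperplane has finite type. Define
$$b_i(s)=\min\{j:\dim V_j(s)=i\},\qquad b(s)=\sum_{i=1}^nb_i(s),\qquad h(s)=\min\{j\ge0:\gamma(s)\in V_j(s)\}.$$

**Theorem 2.** Let $\gamma$ have finite type. Then $\mathcal M_\gamma:L^p\to L^q$ is bounded if $1\le p\le q<\infty$ and
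$$\frac nq>\frac{n-1}p,\qquad b(s)\Big(\frac1p-\frac1q\Big)+\frac{h(s)}q<1\quad\text{for all }s\in I_0. \tag{1}$$
Conversely, boundedness forces $p\le q$ and the non-strict form of (1).

For planar curves of finite type see Li–Wang–Zhai [LWZ]. To my knowledge Theorem 2 is new for all $n\ge3$.

Both theorems follow from an estimate relative to measures, a formulation used in [KLO1, HKL]. Fix a nonzero $\chi\in C_c^\infty((0,1))$ with $0\le\chi\le1$. For a curve on $[0,1]$ put
$$A_\gamma f(x,t)=\int f(x-t\gamma(s))\chi(s)\,ds .$$
A family $\mathfrak G$ of smooth curves on $[0,1]$ is *admissible* if it is bounded in every $C^k$ and $|\det\Gamma(s)|$ has a uniform positive lower bound. Let $\mathfrak M_\alpha$ be the set of Borel measures on $\mathbb R^n\times[1,2]$ with $\mu(B(z,r))\le r^\alpha$ for all balls in $\mathbb R^{n+1}$.

**Theorem 3.** Let $n\le\alpha\le n+1$ and $2<p\le q<\infty$, and suppose
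$$\frac\alpha q>\frac{n-1}p,\qquad \frac{n(n+1)}2\Big(\frac1p-\frac1q\Big)+\frac{n(n+1-\alpha)}q<1. \tag{2}$$
If $\mathfrak G$ is admissible, then $\|A_\gamma f\|_{L^q(\mu)}\le C\|f\|_p$ uniformly in $\gamma\in\mathfrak G$ and $\mu\in\mathfrak M_\alpha$. The non-strict form of (2) is necessary.

The planar case was studied by Ham–Ko–Lee [HKL]. For Lebesgue measure and polynomial curves see Hickman [H].

### The idea

We use the key idea of Xie's work on circular Furstenberg sets [X]. He runs the high–low method of Guth–Solomon–Wang [GSW] with the refined decoupling of Guth–Iosevich–Ou–Wang [GIOW]. Either the wave packet multiplicity is comparable to the incidence count being estimated, and refined decoupling is very efficient, or a thickened configuration has many more incidences, and one uses induction.

Here a frequency piece $F$ of $A_\gamma f$ plays the role of the incidence count. A positive majorant $H$ plays the role of the multiplicity.

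- Where $H$ is not much larger than $|F|$, refined decoupling gives exactly the conditions (2).
- Elsewhere we use that $H$ is dominated by an average of operators of the same kind, taken over the perturbed curves $\gamma+\Gamma u$.

Together these give a self-improving inequality.

Refined decoupling and high–low arguments also appear in [GOS], combined with wave envelope estimates and an induction on the exponent. We need neither of the last two tools. Our frequency decomposition reflects the multiscale geometry in [GGW, GMO], and iterating decoupling for a curve goes back to Pramanik–Seeger [PS].

## 2. Reduction to a self-improving inequality

In Sections 2–6 we assume $n\le\alpha\le n+1$, $2\le p\le q<\infty$ and (2). Put
$$c=n+1-\alpha,\qquad\theta=\frac qp-1\ge0,\qquad\kappa=q-1-\theta,\qquad T_d=\frac{d(d+1)}2 .$$
Then $\kappa=q(1-1/p)\ge1$, and (2) says
$$c+(n-1)\theta<2,\qquad cn+\theta T_n<q. \tag{3}$$
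Implicit constants may depend on $n,\alpha,p,q,\chi,\mathfrak G$ and on a parameter $\varepsilon$ introduced later. We write $e(y)=e^{2\pi iy}$.

Fix an even $\beta\in C_c^\infty((-2,2))$ with $0\le\beta\le1$ and $\beta=1$ on $[-1,1]$. Let $P_1$ have multiplier $\beta(|\xi|)$. For dyadic $R\ge2$ let $P_R$ have multiplier $\beta_R(\xi)=\beta(|\xi|/R)-\beta(2|\xi|/R)$. Define
$$\mathbf B(\mathfrak G,R)=\sup\frac{\|A_\gamma P_Rf\|_{L^q(\mu)}}{\|f\|_1^{1/p}},$$
where the supremum is over $\gamma\in\mathfrak G$, $\mu\in\mathfrak M_\alpha$ and nonzero $f\in L^1$ with $|f|\le1$. Such $f$ satisfy $\|f\|_p^p\le\|f\|_1$ and $\|f\|_2^2\le\|f\|_1$.

**Lemma 4.** If $g\in L^p$ has Fourier support in $B(0,2R)$, $R\ge1$, and $\tilde\gamma$ is any continuous curve, then
$$\|A_{\tilde\gamma}g\|_{L^q(\mu)}\lesssim R^n(1+\|\tilde\gamma\|_\infty)\|g\|_p .$$
In particular, $\mathbf B(\mathfrak G,R)\lesssim R^n$.

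*Proof.* A Schwartz reproducing kernel gives $|g|^p\lesssim R^n|g|^p*(1+|\cdot|)^{-n-1}$. Hence $\sum_Q\sup_Q|g|^p\lesssim R^n\|g\|_p^p$, where $Q$ runs over the unit lattice cubes. For $y\in\mathbb R^n$ we have $\mu\{(x,t):x-ty\in Q\}\lesssim1+|y|$. Now use $\ell^p\subset\ell^q$ and Minkowski's inequality in $s$. ∎

For $u\in\mathbb R^n$ put
$$\gamma_u(s)=\gamma(s)+\Gamma(s)u .$$
For each admissible $\mathfrak G$ choose $u_0>0$ so small that $\mathfrak G'=\{\gamma_u:\gamma\in\mathfrak G,\ |u|\le u_0\}$ is admissible.

**Proposition 5.** There is $\delta_0>0$, depending only on $n,\alpha,p,q$, such that every admissible $\mathfrak G$ satisfies
$$\mathbf B(\mathfrak G,R)\lesssim R^{-\delta_0}\Big(1+\sum_{1\le R'\le R\text{ dyadic}}\mathbf B(\mathfrak G',R')\Big).$$

*Proof of the estimate in Theorem 3, assuming Proposition 5.* Suppose $a>0$ and $\mathbf B(\mathfrak G,R)\lesssim_{\mathfrak G}R^a$ for **every** admissible family. By Proposition 5, the same statement holds with $a-\delta_0$ in place of $a$. By Lemma 4 we may start from $a=(k+\frac12)\delta_0\ge n$ with $k$ an integer. After finitely many steps,
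$$\mathbf B(\mathfrak G,R)\lesssim R^{-\delta_0/2}.$$
Taking $f$ to be an indicator function, this is a restricted type $(p,q)$ bound for $A_\gamma P_R$.

If $p>2$, the pairs $(\lambda p,\lambda q)$ also satisfy our assumptions for $\lambda$ near $1$. Since $p\le q$, the Marcinkiewicz interpolation theorem gives $\delta_1>0$ with
$$\|A_\gamma P_Rf\|_{L^q(\mu)}\lesssim R^{-\delta_1}\|f\|_p .$$
Summing over $R$ proves the estimate for Schwartz $f$.

It extends to $C_c$ by approximation, and to nonnegative lower semicontinuous functions by monotone convergence. It then extends to all Borel $f\in L^p$, because $|f|$ has lower semicontinuous majorants with norm arbitrarily close to $\|f\|_p$. ∎

## 3. Decoupling with a multiplicity weight

For an integer $K\ge2$ and $1\le l\le K$, let
$$\mathcal C_l=\{(u,u^2,\dots,u^d):(l-1)/K\le u\le l/K\}\subset\mathbb R^d .$$

**Decoupling theorem** (Bourgain–Demeter–Guth [BDG]; see also [GLYZ]). *Let $d\ge2$, $\kappa\ge1$, $C_0\ge1$ and $\varepsilon>0$. If $g_l$ are Schwartz functions with Fourier support in the $C_0K^{-d}$-neighbourhood of $\mathcal C_l$, then*
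$$\Big\|\sum_lg_l\Big\|_{2\kappa}^{2\kappa}\lesssim_{d,\kappa,C_0,\varepsilon}K^{\varepsilon+(\kappa-T_d)_+}\Big(\sum_l\|g_l\|_{2\kappa}^2\Big)^\kappa .$$

The critical case is $\kappa=T_d$. The other cases follow by the usual interpolation with $L^2$ and $L^\infty$.

For functions $F$ and $H>0$ on $\mathbb R^{n+1}$ put
$$\mathcal E(F,H)=\int_{\mathbb R^{n+1}}|F|^{2\kappa}H^{1-\kappa}.$$
Pairs with $F\equiv H\equiv0$ are allowed, and are omitted from all sums. Hölder's inequality gives, for $x_l\ge0$ and $y_l>0$,
$$\Big(\sum x_l\Big)^\kappa\Big(\sum y_l\Big)^{1-\kappa}\le\sum x_l^\kappa y_l^{1-\kappa}. \tag{4}$$
Together with $|\sum F_l|^2\le K\sum|F_l|^2$, this gives the trivial bound
$$\mathcal E\Big(\sum_{l=1}^KF_l,\sum_{l=1}^KH_l\Big)\le K^\kappa\sum_l\mathcal E(F_l,H_l). \tag{5}$$
The next lemma is one step of refined decoupling.

**Lemma 6.** Let $2\le d\le n$ and let $E:\mathbb R^d\to\mathbb R^{n+1}$ be linear. Suppose that, for $1\le l\le K$:

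1. $\widehat F_l$ is integrable and compactly supported, and $E^T(\operatorname{supp}\widehat F_l)$ lies in the $C_0K^{-n}$-neighbourhood of $\mathcal C_l$;
2. $H_l(z+Ey)\le C_0(1+K^{-n}|y|)^{C_0}H_l(z)$ for all $z,y$.

Then
$$\mathcal E\Big(\sum F_l,\sum H_l\Big)\lesssim_{C_0,\varepsilon}K^{\varepsilon+(\kappa-T_d)_+}\sum_l\mathcal E(F_l,H_l).$$

*Proof.* Write $F=\sum F_l$ and $H=\sum H_l$. Choose a Schwartz function $\varphi$ on $\mathbb R^d$ with Fourier support in the unit ball and $|\varphi|\ge1$ on the unit ball.

Fix $z$. Apply decoupling to $g_l(y)=\varphi(K^{-n}y)F_l(z+Ey)$, and then (4) with $x_l=\|g_l\|_{2\kappa}^2$ and $y_l=H_l(z)$. This gives
$$\int_{|y|\le K^n}\frac{|F(z+Ey)|^{2\kappa}}{H(z)^{\kappa-1}}dy\lesssim K^{\varepsilon+(\kappa-T_d)_+}\sum_l\int|\varphi(K^{-n}y)|^{2\kappa}\frac{|F_l(z+Ey)|^{2\kappa}}{H_l(z)^{\kappa-1}}dy .$$
Hypothesis 2 is two-sided, since $y$ may be replaced by $-y$, and it also holds for $H$. So we may replace $H(z)$ and $H_l(z)$ by their values at $z+Ey$, at the cost of replacing $|\varphi(K^{-n}y)|^{2\kappa}$ by $(1+K^{-n}|y|)^{-d-1}$. Integrate in $z$ and cancel the common factor $K^{nd}$. ∎

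## 4. Frequency cells

We begin the proof of Proposition 5. Fix $\gamma,\mu,f$ as in the definition of $\mathbf B$. Let $0<\varepsilon\le1/(2n^2)$, to be chosen in terms of $n,\alpha,p,q$, and put
$$K=\lfloor R^\varepsilon\rfloor .$$
By Lemma 4 we may assume that $R$, and hence $K$, is large in terms of $\mathfrak G$ and $\varepsilon$. **In the notation $K^{O(1)}$, the exponent depends only on $n,\alpha,p,q$, and not on $\varepsilon$ or $\mathfrak G$.**

Put $\eta(s,\xi)=\Gamma(s)^T\xi$, so that $\eta_j(s,\xi)=\gamma^{(j)}(s)\cdot\xi$. For $\xi\in\operatorname{supp}\beta_R$ this vector lies in an annulus $\mathcal A=\{\eta:|\eta|\sim R\}$. Given a symbol $m(\eta)$, define
$$\widehat{f_s^m}(\xi)=m(\eta(s,\xi))\widehat{P_Rf}(\xi),\qquad A^mf(x,t)=\int f_s^m(x-t\gamma(s))\chi(s)\,ds .$$

Let $\rho_0=R^{1/n}$, and let $\rho$ run over $\rho_0,2\rho_0,4\rho_0,\dots$. Put
$$\Phi_\rho(\eta)=\prod_{j=2}^n\beta(\eta_j/\rho^j),\qquad\Psi_{\rho_0}=\Phi_{\rho_0},\qquad\Psi_\rho=\Phi_\rho-\Phi_{\rho/2}\quad(\rho>\rho_0).$$
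On $\operatorname{supp}\Psi_\rho$ we have $|\eta_j|\le2\rho^j$ for all $j\ge2$. If $\rho>\rho_0$, we also have $|\eta_j|\ge(\rho/2)^j$ for some $j\ge2$. Thus $\sum\Psi_\rho=1$ on $\mathcal A$, where the sum is over the $O(\log R)$ values $\rho\lesssim R^{1/2}$. Split
$$\Psi_\rho=\Psi_\rho^{\rm st}+\Psi_\rho^{\rm ns},\qquad\Psi_\rho^{\rm st}(\eta)=\Psi_\rho(\eta)\,\beta\Big(\frac{\eta_1}{K\rho}\Big).$$

### The non-stationary part

**Lemma 7.** If $m=\Psi_\rho^{\rm ns}$, then $\|A^mf\|_{L^q(\mu)}\lesssim R^{-2}\|f\|_p$.

*Proof.* For $1\le t\le2$ we have $A^mf(\cdot,t)=k_t*f$, where
$$k_t(x)=\iint e\big((x-t\gamma(s))\cdot\xi\big)\beta_R(\xi)\,m(\eta(s,\xi))\chi(s)\,ds\,d\xi .$$
On the support of the integrand, $|\gamma'(s)\cdot\xi|\ge K\rho$ and $|\gamma^{(j)}(s)\cdot\xi|\lesssim_j\rho^j$ for every $j\ge2$. For $j>n$ the latter holds because $R\le\rho^n$.

In the variable $\rho s$, the phase therefore has first derivative at least $K$ in modulus, and bounded higher derivatives. The amplitude has bounded derivatives of all orders. Repeated integration by parts gives $|k_t(x)|\lesssim_NR^{-N}$ for every $N$.

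All $\xi$-derivatives of the amplitude are bounded, so also $|k_t(x)|\lesssim R^n(1+|x|)^{-2n-2}$. Taking the geometric mean of the two bounds gives
$$|A^mf(x,t)|\lesssim R^{-2}\tilde f(x),\qquad \tilde f=|f|*(1+|\cdot|)^{-n-1}.$$
The lemma follows from $\sum_Q\sup_Q\tilde f^p\lesssim\|f\|_p^p$ and $\mu(Q\times[1,2])\lesssim1$. ∎

### The stationary part

Choose $\varsigma\in C_c^\infty((-1,1))$ whose integer translates sum to $1$. For $\nu\in\mathbb Z^n$ put
$$m(\eta)=\Psi_\rho^{\rm st}(\eta)\prod_{j=1}^n\varsigma\big(K^n\operatorname{arsinh}(\eta_j/\rho)-\nu_j\big).$$
Call $m$ a *cell* if it does not vanish identically on $\mathcal A$. The number of cells, over all $\rho$ and $\nu$, is $\lesssim(K^n\log R)^n\log R\lesssim K^{O(1)}$. We have
$$A_\gamma P_Rf=\sum_{\text{cells }m}A^mf+\sum_\rho A^{\Psi^{\rm ns}_\rho}f. \tag{6}$$

Fix a cell $m$ and a point $a\in\mathcal A$ with $m(a)\ne0$. Put
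$$\lambda_j=\max(\rho,|a_j|),\qquad\ell_j=K^{-n}\lambda_j .$$
Then
$$\lambda_1\le2K\rho,\qquad\lambda_j\le2\rho^j\ \ (j\ge2),\qquad R^{1/(2n)}\le K^{-n}\rho\le\ell_j\lesssim R. \tag{7}$$
The function $\operatorname{arsinh}(y/\rho)$ has derivative $(\rho^2+y^2)^{-1/2}$, and its $k$-th derivative is $O((\rho+|y|)^{-k})$. With (7), this gives, for every multi-index $\mathbf k$,
$$\operatorname{supp}m\subset\{\eta:|\eta_j-a_j|\lesssim\ell_j\text{ for all }j\},\qquad|\partial^{\mathbf k}m|\lesssim_{\mathbf k}\prod_j\ell_j^{-k_j}. \tag{8}$$

There are indices $2\le j_0\le j_1\le n$ such that
$$|\eta_{j_0}|\gtrsim\rho^{j_0},\qquad|\eta_{j_1}|\gtrsim R\qquad\text{on }\operatorname{supp}m. \tag{9}$$
By (8), it suffices to check this at $\eta=a$. Since $|a_1|\lesssim KR^{1/2}$, some $j_1\ge2$ has $|a_{j_1}|\gtrsim R$. If $\rho=\rho_0$, take $j_0=j_1$. Otherwise $|a_j|\gtrsim\rho^j$ for some $j\ge2$. If $j\le j_1$, take $j_0=j$. If $j>j_1$, then $|a_{j_1}|\gtrsim R\gtrsim\rho^j\ge\rho^{j_1}$, and we take $j_0=j_1$.

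From now on write $f_s=f_s^m$.

**Lemma 8.** $\displaystyle\int_0^1\|f_s\|_2^2\,ds\lesssim K\rho^{-1}\|f\|_1$.

*Proof.* By Plancherel's theorem, it suffices to show that, for $\xi\in\operatorname{supp}\beta_R$, the set $Z=\{s:m(\eta(s,\xi))\ne0\}$ has measure $O(K/\rho)$.

We have $|\partial_s\eta_{j_1}|\lesssim R$. By (9), $Z$ is therefore covered by $O(1)$ intervals on which $\eta_{j_1}$ does not vanish. Since $\partial_s\eta_j=\eta_{j+1}$, Rolle's theorem shows that $\eta_{j_0-1}$ takes each value at most $n$ times on each of these intervals.

On $Z$ we have $|\eta_{j_0-1}|\le2K\rho^{j_0-1}$. Changing variables gives
$$\rho^{j_0}|Z|\lesssim\int_Z|\partial_s\eta_{j_0-1}|\,ds\lesssim K\rho^{j_0-1}.\qquad∎$$

### The positive majorant

Choose $\phi\gtrsim(1+|x|)^{-n-1}$ with $\int\phi=1$ and Fourier support in the unit ball. For example, normalize $|\varphi|^2*(1+|\cdot|)^{-n-1}$, where $\varphi\neq0$ is Schwartz with Fourier support in $B(0,1/2)$. Put $g=|f|*\big(R^n\phi(R\,\cdot)\big)$. Then
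$$0<g\le1,\qquad\|g\|_1=\|f\|_1,\qquad g=\sum_{R'\le R}P_{R'}g,\qquad|P_Rf|\lesssim g. \tag{10}$$

Let $M=2n^2+n+1$, and define
$$\Omega(u)=\ell_1\cdots\ell_n\Big(1+\sum_j\ell_j|u_j|\Big)^{-M},\qquad w_s(y)=\int g(y-\Gamma(s)u)\Omega(u)\,du .$$
By (8), $|\check m|\lesssim\Omega$. Since $f_s(y)=\int P_Rf(y-\Gamma(s)u)\check m(u)\,du$, we get
$$|f_s|\lesssim w_s\lesssim1. \tag{11}$$

Choose a Schwartz function $\psi$ with $|\psi|\ge1$ on $[1,2]$ and $\operatorname{supp}\widehat\psi\subset[-1,1]$. On $\mathbb R^{n+1}$ define
$$G_s(x,t)=\psi(t)f_s(x-t\gamma(s)),\qquad W_s(x,t)=w_s(x-t\gamma(s)).$$
For intervals $I\subset[0,1]$ put
$$F_I=\int_IG_s\,\chi(s)\,ds,\qquad H_I=\int_IW_s\,\chi(s)\,ds,\qquad F=F_{[0,1]},\qquad H=H_{[0,1]}.$$
Then $|F_I|\lesssim H_I$, and $H_I$ is positive everywhere unless $\chi\equiv0$ on $I$. Also $|A^mf|\le|F|$ for $1\le t\le2$.

Let $v(s)=(\gamma(s),1)$. The vectors $v(s),v'(s),\dots,v^{(n)}(s)$ form a basis of $\mathbb R^{n+1}$, and their matrix and its inverse are uniformly bounded.

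We have $\widehat G_s(\xi,\tau)=\widehat f_s(\xi)\widehat\psi(\tau+\gamma(s)\cdot\xi)$. So every $\zeta\in\operatorname{supp}\widehat G_s$ satisfies
$$|\zeta|\lesssim R,\qquad|v(s)\cdot\zeta|\le1,\qquad v^{(j)}(s)\cdot\zeta=a_j+O(K^{-n}\lambda_j)\quad(1\le j\le n). \tag{12}$$
Since $\Omega(u+y)\le(1+\sum\ell_j|y_j|)^M\Omega(u)$, we also have
$$W_s\Big(z+\sum_{j=0}^ny_jv^{(j)}(s)\Big)\le\Big(1+\sum_{j=1}^n\ell_j|y_j|\Big)^MW_s(z). \tag{13}$$

## 5. Refined decoupling for one cell

This section proves the following estimate.

**Proposition 9.** There is $\delta\in(0,1]$, depending only on $n,\alpha,p,q$, such that
$$\int|F|^{q+\kappa-1}H^{1-\kappa}\,d\mu\lesssim K^{O(1)}R^{-\delta}\|f\|_1^{q/p}.$$

### Step 1. Regular scales

Let $N$ be the largest integer with $K^N\le\rho$, so that $N\lesssim1/\varepsilon$. Put $r_k=K^{-k}$. Call $k\in\{0,\dots,N-1\}$ *regular of degree* $d=d_k\in\{1,\dots,n\}$ if $k\ge n$ and
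$$\lambda_jr_k^j\le K^{-n}\lambda_dr_k^d\qquad\text{for all }j\in\{1,\dots,n\}\setminus\{d\}. \tag{14}$$
Below, $\prod_k$ always denotes a product over the regular $k$.

**Lemma 10.**

(a) Only $O_n(1)$ indices $k$ are not regular.

(b) If $k$ is regular of degree $d$, then $d\ge2$ and $\lambda_d=|a_d|$.

(c) We have
$$\rho\ge\prod_kK,\qquad\lambda_j\lesssim K^{O(1)}\prod_kK^{\min(j,d_k)},\qquad R\lesssim K^{O(1)}\prod_kK^{d_k}.$$

*Proof.* (a) If $k\ge n$ is not regular, two of the numbers $\lambda_jr_k^j$ have ratio in $[K^{-n},K^n]$. For a fixed pair of indices this happens for at most $2n+1$ values of $k$.

(b) Note that $\rho r_k\ge1$. If $d=1$, then (9), (14) and (7) give
$$\rho r_k\le(\rho r_k)^{j_0}\lesssim\lambda_{j_0}r_k^{j_0}\le2K^{1-n}\rho r_k,$$
which is false for large $K$. So $d\ge2$. Then (14) gives $\lambda_d>\lambda_1\ge\rho$, and hence $\lambda_d=|a_d|$.

(c) The first bound is clear. Put $L_j(r)=\max_{1\le i\le j}\lambda_ir^i$. We always have $L_j(r_k)\le K^jL_j(r_{k+1})$. If $k$ is regular of degree $d\le j$, then
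$$L_j(r_k)=\lambda_dr_k^d\le K^dL_j(r_{k+1}).$$
Also $L_j(r_N)\le2K^n$, by (7) and $\rho r_N<K$. Since $\lambda_j\le L_j(1)$, multiplying these inequalities and using (a) gives the second bound. The third follows from the second, because $R\lesssim\lambda_{j_1}$. ∎

### Step 2. Decoupling at a regular scale

Let $\mathcal I_k$ be the partition of $[0,1]$ into intervals of length $r_k$.

**Lemma 11.** If $k$ is regular of degree $d$ and $I\in\mathcal I_k$, then
$$\mathcal E(F_I,H_I)\lesssim K^{\varepsilon+(\kappa-T_d)_+}\sum_{J\in\mathcal I_{k+1},\,J\subset I}\mathcal E(F_J,H_J).$$

*Proof.* Write $r=r_k$, $I=[s_0,s_0+r]$ and $L=\lambda_dr^d=|a_d|r^d$. Let $E$ be the matrix with columns
$$E_i=\frac{(-1)^i\,i!}{a_dr^d}\;r^{d-i}v^{(d-i)}(s_0),\qquad1\le i\le d .$$
Let $s=s_0+ru$ with $0\le u\le1$. Taylor expansion about $s$ gives
$$r^{d-i}v^{(d-i)}(s_0)=\sum_{j=d-i}^n\frac{(-u)^{j-d+i}}{(j-d+i)!}\,r^jv^{(j)}(s)+O(r^{n+1}). \tag{15}$$
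We verify the two hypotheses of Lemma 6.

*Hypothesis 1.* Let $\zeta\in\operatorname{supp}\widehat G_s$. By (12) and (14):

- $r^dv^{(d)}(s)\cdot\zeta=a_dr^d+O(K^{-n}L)$;
- $r^j|v^{(j)}(s)\cdot\zeta|\lesssim\lambda_jr^j\le K^{-n}L$ for $1\le j\le n$, $j\ne d$;
- $|v(s)\cdot\zeta|\le1\le\lambda_1r\le K^{-n}L$;
- $r^{n+1}|\zeta|\lesssim r\cdot\lambda_{j_1}r^{j_1}\le rL\le K^{-n}L$, using $k\ge n$.

Pairing (15) with $\zeta$ therefore gives $E_i\cdot\zeta=u^i+O(K^{-n})$. Letting $s$ range over the $l$-th subinterval $J$ of $I$ proves hypothesis 1 for $F_J$.

*Hypothesis 2.* Expand the remainder in (15) in the basis $v(s),\dots,v^{(n)}(s)$. For $1\le j\le n$, the coefficient of $v^{(j)}(s)$ in $E_i$ is then $O(r^j/L)=O(1/\lambda_j)$. Since $\ell_j=K^{-n}\lambda_j$, (13) gives
$$W_s(z+Ey)\lesssim(1+K^{-n}|y|)^MW_s(z).$$
Integrating against $\chi(s)\,ds$ over $J$ proves hypothesis 2. ∎

### Step 3. Iteration

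Use Lemma 11 at regular scales and (5) at the others. There are $N\lesssim1/\varepsilon$ steps, and $K^{N\varepsilon}\le R^\varepsilon\le2K$. By Lemma 10(a),
$$\mathcal E(F,H)\lesssim K^{O(1)}\prod_kK^{(\kappa-T_{d_k})_+}\sum_{I\in\mathcal I_N}\mathcal E(F_I,H_I).$$
For the last sum we use, in turn, $|F_I|\lesssim H_I$, Hölder's inequality in $s$, (11) with $\kappa+1\ge2$, and Lemma 8:
$$\sum_{I\in\mathcal I_N}\mathcal E(F_I,H_I)\lesssim\sum_{I\in\mathcal I_N}\|F_I\|_{\kappa+1}^{\kappa+1}\le r_N^\kappa\int_0^1\|G_s\|_{\kappa+1}^{\kappa+1}ds\lesssim r_N^\kappa\int_0^1\|f_s\|_2^2\,ds\lesssim\Big(\frac K\rho\Big)^{\kappa+1}\|f\|_1 .$$
Therefore
$$\mathcal E(F,H)\lesssim K^{O(1)}\rho^{-\kappa-1}\|f\|_1\prod_kK^{(\kappa-T_{d_k})_+}. \tag{16}$$

### Step 4. Passing to $\mu$

Put $U=|F|^{2\kappa}H^{1-\kappa}$. Since $F$ has Fourier support in $B(0,CR)$, for every $A>0$ we have
$$|F(z)|^{2\kappa}\lesssim_A\int|F(z')|^{2\kappa}R^{n+1}(1+R|z-z'|)^{-A}dz' .$$
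By (13) and (7), $H(z')\lesssim(1+R|z-z'|)^MH(z)$. Hence
$$U(z)\lesssim\int U(z')R^{n+1}(1+R|z-z'|)^{-n-2}dz' .$$
The ball condition on $\mu$ now gives
$$\int U\,d\mu\lesssim R^{n+1-\alpha}\int U=R^c\,\mathcal E(F,H). \tag{17}$$

### Step 5. A pointwise bound

Let $1\le t\le2$. Since $|\gamma'|\gtrsim1$ and $|\gamma''|\lesssim1$, we have $|\{s:|y-t\gamma(s)|\le r\}|\lesssim r$ for all $y$ and $r>0$. Change variables in the definition of $w_s$ and use $\ell_j\ge K^{-n}\rho$. This gives
$$H(x,t)\lesssim\ell_1\cdots\ell_n\int g(y)\int_0^1\big(1+K^{-n}\rho|x-y-t\gamma(s)|\big)^{-M}ds\,dy .$$
The inner integral is $O(K^n/\rho)$. Thus
$$|F(x,t)|\lesssim H(x,t)\lesssim\rho^{-1}\lambda_1\cdots\lambda_n\|f\|_1\qquad(1\le t\le2). \tag{18}$$

### Step 6. The exponents

Since $q=\kappa+1+\theta$, the integrand in Proposition 9 equals $|F|^\theta U$. By (16), (17) and (18),
$$\int|F|^\theta U\,d\mu\lesssim K^{O(1)}\|f\|_1^{q/p}\,R^c\rho^{-q}(\lambda_1\cdots\lambda_n)^\theta\prod_kK^{(\kappa-T_{d_k})_+}.$$
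By Lemma 10(c), this is $\lesssim K^{O(1)}\|f\|_1^{q/p}\prod_kK^{X(d_k)}$, where
$$X(d)=cd+\theta D_d+(\kappa-T_d)_+-q,\qquad D_d=\sum_{j=1}^n\min(j,d)=dn-\frac{d(d-1)}2 .$$

We claim that $X(d)<0$ for $2\le d\le n$.

If $\kappa\le T_d$, then $D_d\le T_n$ and (3) give
$$X(d)\le cn+\theta T_n-q<0 .$$

If $\kappa>T_d$, then $X(d)=cd+\theta(D_d-1)-(T_d+1)$. Now
$$D_d-1=d(n-1)-\frac{(d-1)(d-2)}2,\qquad T_d+1=2d+\frac{(d-1)(d-2)}2 .$$
So (3) gives
$$X(d)\le d\big(c+(n-1)\theta-2\big)<0 .$$

Choose $\delta\in(0,1]$ with $X(d)\le-\delta d$ for all $2\le d\le n$. By Lemma 10(b) and (c),
$$\prod_kK^{X(d_k)}\le\Big(\prod_kK^{d_k}\Big)^{-\delta}\lesssim K^{O(1)}R^{-\delta}.$$
This proves Proposition 9. ∎

## 6. Proof of Proposition 5

We first bound $H$ by averages over perturbed curves. Substitute $u\mapsto tu$ in the definition of $w_s$. For $1\le t\le2$ this gives
$$H(x,t)=\int A_{\gamma_u}g(x,t)\,t^n\Omega(tu)\,du\le2^n\int A_{\gamma_u}g(x,t)\,\Omega(u)\,du .$$

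If $|u|\le u_0$, then $\gamma_u\in\mathfrak G'$, and (10) gives
$$\|A_{\gamma_u}g\|_{L^q(\mu)}\le\sum_{R'\le R}\mathbf B(\mathfrak G',R')\,\|f\|_1^{1/p}.$$
For $|u|>u_0$ we use Lemma 4. By (7) and the choice of $M$,
$$R^n\int_{|u|>u_0}(1+|u|)\Omega(u)\,du\lesssim R^n\int|u|^{2n^2}\Omega(u)\,du\lesssim R^n(\min_j\ell_j)^{-2n^2}\le1 .$$
Write $\mathbf B^*=1+\sum_{R'\le R}\mathbf B(\mathfrak G',R')$. Minkowski's inequality now gives
$$\|H\|_{L^q(\mu)}\lesssim\mathbf B^*\|f\|_1^{1/p}. \tag{19}$$

We now apply the dichotomy. Put $S=R^{\delta/(2q)}$. At each point, either $H\le S|F|$ or $|F|<H/S$. Hence
$$|F|^q\le S^{\kappa-1}|F|^{q+\kappa-1}H^{1-\kappa}+S^{-q}H^q .$$
Integrate against $\mu$, and use Proposition 9, (19) and $S^{\kappa-1}\le S^q=R^{\delta/2}$. We obtain
$$\|A^mf\|_{L^q(\mu)}\le\|F\|_{L^q(\mu)}\lesssim K^{O(1)}R^{-\delta/(2q)}\,\mathbf B^*\|f\|_1^{1/p}.$$

Sum over the $K^{O(1)}$ cells in (6), and use Lemma 7 for the remaining terms. This gives
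$$\mathbf B(\mathfrak G,R)\lesssim K^{C_*}R^{-\delta/(2q)}\,\mathbf B^*,$$
where $C_*$ depends only on $n,\alpha,p,q$. Choose $\varepsilon$ with $C_*\varepsilon\le\delta/(4q)$. Proposition 5 follows with $\delta_0=\delta/(4q)$. ∎

## 7. The maximal theorems and sharpness

### Rescaling

Let $\gamma$ have finite type. Fix $s_0\in I_0$, and write $b_i,b,h$ for the values of these functions at $s_0$. The vectors $\gamma^{(b_i)}(s_0)$ form a basis of $\mathbb R^n$. In this basis, the $i$-th coordinate of $\gamma(s_0+u)-\gamma(s_0)$ is $u^{b_i}\varphi_i(u)$, where $\varphi_i$ is smooth and $\varphi_i(0)=1/b_i!$.

Let $\sigma\ne0$ be small, with $s_0+3\sigma\in I_0$. In the same basis put $\Lambda_\sigma=\operatorname{diag}(\sigma^{b_i})$. Then
$$\gamma(s_0+\sigma u)=\Lambda_\sigma\big(y_\sigma+\gamma^\sigma(u)\big),\qquad\gamma^\sigma(u)=\big(u^{b_i}\varphi_i(\sigma u)\big)_{i=1}^n,\qquad y_\sigma=\Lambda_\sigma^{-1}\gamma(s_0).$$
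We have $|\det\Lambda_\sigma|=|\sigma|^b$ and $1+|y_\sigma|\sim|\sigma|^{-h}$.

As $\sigma\to0$, the curves $\gamma^\sigma$ converge in $C^\infty([0,3])$ to $(u^{b_i}/b_i!)_i$. A Vandermonde determinant shows that this limit is nondegenerate for $u>0$. So for small $\sigma$, the curves $\gamma^\sigma|_{[1/2,3]}$, affinely reparametrized by $[0,1]$, form an admissible family. In particular, $\gamma$ is nondegenerate on some interval.

On any such interval $b(s)=T_n$ and $h(s)\le n$, and **$h(s)=n$ at some point**. Otherwise $\gamma=\sum_{i=1}^{n-1}c_i\gamma^{(i)}$ on the interval, with smooth $c_i$. Differentiating and comparing coefficients gives
$$c_{n-1}=0,\qquad c_{i-1}=-c_i'\quad(2\le i\le n-1),\qquad c_1'=1 .$$
The first two relations force $c_1\equiv0$, which contradicts the third.

### Sufficiency in Theorem 2

Applying (1) at a point with $(b,h)=(T_n,n)$ gives (2) with $\alpha=n$. It also gives $n/p\le T_n(1/p-1/q)+n/q<1$, so $p>2$. Thus Theorem 3 applies.

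By the approximation argument in Section 2, it suffices to treat $0\le f\in C_c$. Define
$$\mathcal M^\sigma f(x)=|\sigma|\sup_{1\le t\le2}\int_1^2f(x-t\gamma(s_0+\sigma u))\,du .$$
Choose a Borel function $t(x)\in[1,2]$ attaining the supremum at the point $\Lambda_\sigma x$. Then
$$\mathcal M^\sigma f(\Lambda_\sigma x)=|\sigma|\int_1^2(f\circ\Lambda_\sigma)\big(x-t(x)y_\sigma-t(x)\gamma^\sigma(u)\big)\,du .$$

Let $\mu$ be the image of Lebesgue measure under $x\mapsto(x-t(x)y_\sigma,t(x))$. The preimage of a ball of radius $r$ lies within distance $r$ of a segment of length $2r|y_\sigma|$. Hence $\mu(B(z,r))\lesssim|\sigma|^{-h}r^n$.

Apply Theorem 3 to the curves $\gamma^\sigma$, with a cutoff equal to $1$ for $u\in[1,2]$. This gives
$$\|\mathcal M^\sigma f\|_q\lesssim|\sigma|^{1-b(1/p-1/q)-h/q}\|f\|_p .$$
The exponent is positive by (1). Summing over $\sigma=\pm2^{-k}$, $k\ge k_0$, bounds the maximal operator over a neighbourhood of $s_0$ in $I_0$. Compactness of $I_0$ completes the proof.

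### Necessity in Theorem 2

We use the standard examples.

- Sums of widely separated translates of a bump function force $p\le q$.
- Let $f$ be the indicator of the $\sigma$-neighbourhood of $-\gamma(I_0)$. Then $\mathcal M_\gamma f\gtrsim1$ on $B(0,\sigma)$, so $\sigma^{n/q}\lesssim\sigma^{(n-1)/p}$.
- Let $f$ be the indicator of $\Lambda_\sigma B(0,C)$, with $C$ large. Then $\mathcal M_\gamma f\ge|\sigma|$ on $\Lambda_\sigma\big(\bigcup_{1\le t\le2}B(ty_\sigma,1)\big)$, a set of measure $\gtrsim|\sigma|^{b-h}$. So $|\sigma|^{1+(b-h)/q}\lesssim|\sigma|^{b/p}$.

Letting $\sigma\to0$ gives the non-strict form of (1). ∎

### Proof of Theorem 1

For a nondegenerate curve, $b(s)\equiv T_n$ and $\max_sh(s)=n$. So (1) is exactly the pair of strict inequalities in Theorem 1. Their non-strict forms, together with $p\le q$, define the stated triangle. ∎

### Necessity in Theorem 3

Recall that $c=n+1-\alpha\in[0,1]$.

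First let $\mu$ be a small constant times $\sigma^{-c}$ times Lebesgue measure on $B((0,\frac32),\sigma)$. Then $\mu\in\mathfrak M_\alpha$. Testing on the indicator of the $C\sigma$-neighbourhood of $-\frac32\gamma([0,1])$ gives $\alpha/q\ge(n-1)/p$.

Next choose $s_0$ with $\chi(s_0)>0$, and let
$$\Pi=\{(x,t):1\le t\le2,\ x-t\gamma(s_0)\in\Lambda_\sigma B(0,1)\}.$$
This set has measure $\sim\sigma^{T_n}$ and lies within $O(\sigma^n)$ of a hyperplane. So a small constant times $\sigma^{-nc}\mathbf 1_\Pi\,dx\,dt$ belongs to $\mathfrak M_\alpha$. If $f$ is the indicator of $\Lambda_\sigma B(0,C)$, then $A_\gamma f\gtrsim\sigma$ on $\Pi$. Hence $\sigma^{1+(T_n-nc)/q}\lesssim\sigma^{T_n/p}$, which gives the non-strict form of the second condition in (2). ∎
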